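# Weak random fields preserve ferromagnetic order up to the critical temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Ising model on $\mathbb Z^d$, $d\ge3$, with any translation-invariant, irreducible, summable ferromagnetic pair interaction. We prove that phase coexistence survives a weak i.i.d. random field at every temperature below the critical temperature of the pure model. The field needs no moments. It need not be symmetric, in which case coexistence occurs at a small uniform field. The same holds in every dimension for interactions bounded below by $c|z|^{-\alpha}$ with $\alpha<3d/2$. The proof uses no contours.

## 1. Introduction

Let $J:\mathbb Z^d\to[0,\infty)$ satisfy $J_0=0$, $J_z=J_{-z}$ and $W:=\sum_zJ_z<\infty$. Assume that $\{z:J_z>0\}$ generates $\mathbb Z^d$. Let $(h_x)$ be i.i.d. real random variables and let $t\in\mathbb R$. The formal Hamiltonian is
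$$H(\sigma)=-\sum_{\{x,y\}}J_{x-y}\sigma_x\sigma_y-\sum_x(h_x+t)\sigma_x .$$

At temperature $T>0$, let $\mu^\pm_{\Lambda,h+t}$ be the Gibbs measures in $\Lambda$ with $\pm$ boundary condition, and let $\mu^\pm_{h+t}$ be their infinite-volume limits. Put
$$m^\pm(t)=\mathbb E\,\mu^\pm_{h+t}(\sigma_0).$$
Let $m^*(T)$ be the spontaneous magnetization of the pure model ($h=0$, $t=0$), with $m^*(0)=1$. Let $T_c=\sup\{T:m^*(T)>0\}$.

### Previous results

*Nearest-neighbour interactions.* Imry and Ma [IM] predicted that order survives weak disorder when $d\ge3$. Imbrie [I] proved this at zero temperature, and Bricmont and Kupiainen [BK] at low temperature. Ding and Zhuang [DZ] gave a short proof based on the symmetry of the field; see also [CZLZ]. Ding, Liu and Xia [DLX] reached all $T<T_c$ for Gaussian fields.

*The interactions $J_z=|z|^{-\alpha}$.* The main theorem of Maia's thesis [Ma], obtained with Affonso and Bissacot [ABM], gives coexistence for $d\ge3$ and $\alpha>d$. It requires sufficiently low temperature and a weak Gaussian or symmetric Bernoulli field. After the partial result [COP], Ding, Huang and Maia [DHM] treated $d=1$, $1<\alpha<3/2$ and $d=2$, $2<\alpha\le3$, for Gaussian fields and again at sufficiently low temperature. For the remaining exponents in $d\le2$, a Gaussian field destroys coexistence, by Aizenman and Wehr [AW].

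### The result

We assume one of the following conditions.

- **(I)** $d\ge3$. In this case set $s=1$.
- **(II)** $J_z\ge c|z|^{-\alpha}$ for all $z\ne0$, where $c>0$ and $d<\alpha<3d/2$. In this case set $s=\alpha-d$.

In both cases $s<d/2$. Fix $\gamma\in(s,d/2)$.

**Theorem 1.** *Assume (I) or (II). For every $T_1\in(0,T_c)$ and $\delta>0$ there is $\varepsilon>0$ with the following property. If $0<T\le T_1$ and $\mathbb E\min(1,|h_0|)\le\varepsilon$, then there is a non-random $t\in[-\delta,\delta]$ such that*
$$\mu^+_{h+t}\neq\mu^-_{h+t}\ \text{ almost surely},\qquad |m^\pm(t)\mp m^*(T)|\le\delta .$$
*If the law of $h_0$ is symmetric, one can take $t=0$.*

This contains the theorem of [Ma, ABM] and extends it in three directions.

1. **Temperature.** Every $T<T_c$ is allowed. To my knowledge this was not known for any infinite-range interaction on $\mathbb Z^d$. It also improves [DHM] for all $\alpha<3d/2$.
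2. **Interaction.** For $d\ge3$, no decay rate or regularity of $J$ is required.
3. **Field.** No symmetry or moment is assumed. This goes beyond [DLX] even for nearest neighbours.

The threshold $T_c$ is optimal. Ding, Song and Sun [DSS, Theorem 1.1] proved that, in any finite ferromagnet,
$$\langle\sigma_o\rangle_{g+k}-\langle\sigma_o\rangle_{g-k}\le\langle\sigma_o\rangle_k-\langle\sigma_o\rangle_{-k}$$
for all fields $g$ and $k\ge0$. Taking $k$ to be the boundary field gives uniqueness in every external field when $T>T_c$. Hence, for a symmetric field scaled by $\varepsilon$, the critical temperature converges to $T_c$ as $\varepsilon\to0$.

Among the power laws not excluded by [AW], Theorem 1 omits only the marginal case $d=2$, $\alpha=3$. We prove nothing about that case.

### Outline and tools

At scale $\ell$, domain walls should cost at least $\ell^{-s}$ per site, while the disorder gains about $\ell^{-d/2}$. We show by induction on $\ell$ that any $K$ random configurations with total excess free energy at most $\ell^{-\gamma}$ typically share a rigid core in a block of side $\ell$.

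Passing to a larger scale reduces the number $K$ of configurations we can handle. The key step, Lemma 5, restores it. Sorting independent replicas site by site reduces a statement about $K$ configurations to one about roughly $\sqrt K$.

Several ingredients adapt known ideas. Section 2 combines the Gumbel-max trick with the sequential (Knothe) coupling, used in [GRST] to prove the four functions theorem. Section 3 uses Marton's coupling [Mar]. Section 5 adapts the surface tension argument of Lebowitz and Pfister [LP].

We use the FKG and Griffiths inequalities freely. We also use the standard facts that the pressure of a summable periodic interaction exists independently of boundary conditions, and that $m^*$ is the right derivative of the pure pressure at zero field (see [FV]). The only deeper input is the following result of Raoufi [R, Corollary 1].

> For $J$ as above, $m^*$ is continuous on $(0,T_c)$.

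## 2. A variational description

Fix $T\ge0$, $|t|\le1$ and the law of $h$. Throughout, $\Lambda$ is a cube, and limits in $\Lambda$ are taken as its side tends to infinity. At scale $\ell$ we write $b=[0,\ell)^d\cap\mathbb Z^d$. The translates of $b$ by $\ell\mathbb Z^d$ are called *blocks*. For a cube $B$, let $u_B(\sigma)=|B|^{-1}\sum_{x\in B}\sigma_x$.

Let $(\eta_x)$ be i.i.d. and independent of $h$, with $\mathbb P(\eta_x\le a)=(1+e^{-2a})^{-1}$. We call $\omega=(h,\eta)$ the *noise*. Let $[a]$ be the point of $[-W-2,W+2]$ nearest to $a$, and set
$$\zeta_x=[h_x+T\eta_x]+t,\qquad G_\Lambda(\sigma)=\sum_{\{x,y\}\subset\Lambda}J_{x-y}\sigma_x\sigma_y+\sum_{x\in\Lambda}\zeta_x\sigma_x .$$
Let $\prec$ be the lexicographic order on $\mathbb Z^d$.

**Definition.** An *$\ell$-periodic family* is a finite list $\mathcal S=(\sigma^1,\dots,\sigma^K)$ of random configurations in $\{\pm1\}^{\mathbb Z^d}$, coupled with the noise, with the two properties below. We write $\mathcal S_x=(\sigma^1_x,\dots,\sigma^K_x)$.

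- The law of $(\mathcal S,\omega)$ is invariant under $\ell\mathbb Z^d$.
- *Causality:* for every $x$, $(\eta_y)_{y\succeq x}$ is independent of $\big(h,(\eta_y,\mathcal S_y)_{y\prec x}\big)$.

A *state* is a family with one member. Its energy is
$$\mathcal E(\sigma)=-\lim_\Lambda\frac{\mathbb E\,G_\Lambda(\sigma)}{|\Lambda|}=-\ell^{-d}\sum_{x\in b}\mathbb E\Big[\tfrac12\sum_yJ_{x-y}\sigma_x\sigma_y+\zeta_x\sigma_x\Big].$$
Its *cost* is $F(\sigma)=\mathcal E(\sigma)-\inf\mathcal E\ge0$, where the infimum is over all states of all periods. The cost $F(\mathcal S)$ of a family is the sum of the costs of its members.

Causality says exactly that the conditional law of $(\mathcal S_y)_{y\prec x}$ given $\omega$ depends only on $h$ and $(\eta_y)_{y\prec x}$. It is therefore preserved by translating spins and noise together, by taking mixtures, and by applying a function site by site. We use three further constructions.

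**Joining.** Finitely many $\ell$-periodic families can be realized on the same noise, conditionally independently given $\omega$. Their union is again an $\ell$-periodic family.

**Tiling.** Suppose that in each large cube $\Lambda$ made of blocks we are given spins and noise satisfying causality within $\Lambda$. Tile $\mathbb Z^d$ with independent copies, translate by a uniform element of $\Lambda\cap\ell\mathbb Z^d$, and take a subsequential weak limit. Limits exist because the noise has a fixed law, and independence is preserved in the limit. We obtain an $\ell$-periodic family. Since $J$ is summable and $\zeta_x$ is a bounded continuous function of the noise, each member has energy $-\lim|\Lambda|^{-1}\mathbb E\,G_\Lambda$ along the subsequence.

**Sorting.** For a family $(\sigma,\sigma')$, inspection of each pair of sites gives
$$F(\sigma)+F(\sigma')-F(\sigma\vee\sigma')-F(\sigma\wedge\sigma')=2\ell^{-d}\sum_{x\in b}\sum_yJ_{x-y}\,\mathbb P(\sigma_x=\sigma'_y\ne\sigma'_x=\sigma_y).\tag{1}$$
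A list can be sorted by a fixed sequence of pairwise max/min operations. Hence *sorting the members of a family site by site does not increase its cost.* In particular, the sitewise maximum and minimum of $\mathcal S$ each cost at most $F(\mathcal S)$. If $\mathcal S$ has at least two members, this bounds the sum of their two costs.

For $T>0$, a function $\phi$ on $[-1,1]$, and $\Lambda$ made of blocks, put
$$V_\phi(\sigma)=\ell^d\sum_{\text{blocks }b'\subset\Lambda}\phi(u_{b'}(\sigma)),\qquad \Pi_\ell(\phi)=\lim_\Lambda\frac T{|\Lambda|}\log\mu^+_{\Lambda,0}\big(e^{V_\phi/T}\big).$$

**Lemma 2.** *Let $T>0$.*

*(a) There are $1$-periodic states $\tau^\pm$ of zero cost whose spins have law $\mathbb E\mu^\pm_{h+t}$.*

*(b) Let $h=0$ and $t=0$. If $\phi$ is $1$-Lipschitz and $\sigma$ is an $\ell$-periodic state, then*
$$\mathbb E\,\phi(u_b(\sigma))\le F(\sigma)+\Pi_\ell(\phi).$$

*Proof.* We have $\mathbb E|a+\eta_x|=\log(2\cosh a)$. So every $\pm1$-valued random variable $\xi$ satisfies
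$$\mathbb E[\eta_x\xi]\le\inf_a\{\log(2\cosh a)-a\,\mathbb E\xi\}=\operatorname{Ent}(\xi),$$
where Ent is Shannon entropy. Equality holds for $\xi=\operatorname{sign}(a+\eta_x)$, which has mean $\tanh a$.

Apply this conditionally on $h$ and the earlier spins in $\Lambda$. For causal $\sigma$ and almost every fixed $h$,
$$\mathbb E\Big[\sum_{x\in\Lambda}\eta_x\sigma_x\Bigm| h\Big]\le\operatorname{Ent}(\sigma_\Lambda\mid h).\tag{2}$$
Any $h$-dependent law of full support can be realized causally with equality in (2). To do so, generate the spins in order as $\operatorname{sign}(a_x+\eta_x)$, where $\tanh a_x$ is the required conditional mean.

Let $H_\Lambda$ be the Hamiltonian with free boundary condition, and let $c_x=(|h_x+T\eta_x|-W-2)_+$. Then
$$G_\Lambda(\sigma)\ge-H_\Lambda(\sigma)+T\sum_{x\in\Lambda}\eta_x\sigma_x-\sum_{x\in\Lambda}c_x.\tag{3}$$
Equality holds if $\sigma_x=\operatorname{sign}(h_x+T\eta_x)$ wherever $c_x>0$.

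Flipping a spin that violates this last condition preserves causality. It increases $G_\Lambda$ by at least $2(W+1)-2W=2$, and it changes $V_\phi$ by at most $2$. Make all such flips, then use (2) and the finite-volume Gibbs variational principle. Every state $\sigma$ then satisfies
$$\mathbb E[G_\Lambda(\sigma)+V_\phi(\sigma)\mid h]\le\Psi_\Lambda(\phi):=T\log\sum_{\sigma'}e^{(-H_\Lambda+V_\phi)(\sigma')/T}-\sum_{x\in\Lambda}\mathbb E[c_x\mid h].\tag{4}$$

Conversely, realize $\mu^\pm_{\Lambda,h+t}$ with equality in (2). By (3),
$$\mathbb E[G_\Lambda\mid h]\ge\Psi_\Lambda(0)-2\sum_{x\in\Lambda,\,y\notin\Lambda}J_{x-y}=\Psi_\Lambda(0)-o(|\Lambda|).\tag{5}$$
In particular, (4) and (5) show that $\Psi_\Lambda(0)$ is a bounded function of $h$.

Tile these realizations along any subsequence and compare with (4) for $\phi=0$. This shows that $|\Lambda|^{-1}\mathbb E\Psi_\Lambda(0)\to-\inf\mathcal E$ and that the tiled states have zero cost. Their spin laws are $\mathbb E\mu^\pm_{h+t}$, by monotonicity in the volume. This proves (a). Dividing (4) by $|\Lambda|$ and passing to the limit proves (b). ∎

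## 3. Making block variables independent of the noise

Put $e_\ell=(2W+4)\,\ell^{-d/2}$. The following lemma is our form of the Imry–Ma estimate.

**Lemma 3 (decoupling).** *Let $\mathcal S$ be an $\ell$-periodic family. For each block $b'$, let $\xi_{b'}$ be a fixed function of the spins of $\mathcal S$ in $b'$, taking at most $2^k$ values. There is an $\ell$-periodic family with the same spin law such that:*

- *the field $(\xi_{b'})_{b'}$ is independent of the noise;*
- *the cost of each member has increased by at most $\sqrt k\,e_\ell$.*

*Proof.* Let $\Lambda$ be made of blocks, with sites $x_1\prec\dots\prec x_n$, and let $\xi=(\xi_{b'})_{b'\subset\Lambda}$. List the noise as
$$(\omega_1,\dots,\omega_{2n})=(h_{x_1},\dots,h_{x_n},\eta_{x_1},\dots,\eta_{x_n}).$$
Let $\mathcal G_i$ be generated by $\omega_1,\dots,\omega_i$ and the spins $\mathcal S_{x_j}$ with $n+j\le i$. By causality, $\omega_i$ is independent of $\mathcal G_{i-1}$.

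Let $\pi_i$ be the law of $\omega_i$, and let $\hat\pi_i$ be its conditional law given $\mathcal G_{i-1}$ and $\xi$. The mean relative entropy of $\hat\pi_i$ with respect to $\pi_i$ equals the conditional mutual information
$$I(\omega_i;\xi\mid\mathcal G_{i-1})\le\operatorname{Ent}(\xi\mid\mathcal G_{i-1})-\operatorname{Ent}(\xi\mid\mathcal G_i).$$
These quantities sum to at most $\operatorname{Ent}(\xi)\le kn\ell^{-d}$. By the Pinsker and Cauchy–Schwarz inequalities,
$$\sum_{i=1}^{2n}\mathbb E\|\hat\pi_i-\pi_i\|_{\rm TV}\le n\sqrt k\,\ell^{-d/2}.\tag{6}$$

Using a fresh uniform variable $U_i$, construct $\omega_i'$ so that, given $\mathcal G_{i-1}$ and $\xi$, the pair $(\omega_i,\omega'_i)$ is a maximal coupling of $\hat\pi_i$ and $\pi_i$. Let $\mathcal G'_i$ be generated by $\mathcal G_i$, $\xi$ and $U_1,\dots,U_i$. Then $\omega'_i$ has law $\pi_i$, is $\mathcal G'_i$-measurable, and is independent of $\mathcal G'_{i-1}$.

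Thus $\omega'$ has the law of the noise and is independent of $\xi$. The unchanged spins are causal with respect to $\omega'$. Each changed noise variable changes $G_\Lambda$ by at most $2W+4$. By (6), $|\Lambda|^{-1}\mathbb E\,G_\Lambda$ changes by at most $\sqrt k\,e_\ell$ for each member.

Now tile. Independence from the noise survives the random translation, because the noise has the same law under every translation. It also survives the weak limit. ∎

## 4. A finite-size criterion

Fix $m\in(0,1]$. **All tolerances $a$ in this section, in hypotheses and in conclusions, are required to lie in $(0,m/6]$.**

The *label* of $\sigma$ in a cube $B$ is $\chi_B(\sigma)=\operatorname{sign}u_B(\sigma)$, with $\operatorname{sign}0=+1$. The *core* of a family $\mathcal S$ in $B$ is
$$A_B(\mathcal S)=\{x\in B:\ \sigma_x=\chi_B(\sigma)\text{ for every member }\sigma\}.$$
The cube $B$ is *$a$-good* for $\mathcal S$ if
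$$|A_B(\mathcal S)|\ge(m-a)|B|\quad\text{and}\quad m-3a\le|u_B(\sigma)|\le m+a\ \text{ for every member }\sigma.$$
In a good cube, the density of the core and each $|u_B(\sigma)|$ are at least $m/2$. Goodness depends only on the spins, and it passes to subfamilies.

Let $\mathrm{Good}(\ell,K,\lambda,a,q)$ denote the following statement.

> For every $\ell$-periodic family with at most $K$ members and cost at most $\lambda$, the block $b$ is $a$-good with probability at least $1-q$.

The next three lemmas improve $q$, $K$ and $\ell$ in turn.

**Lemma 4.** *For every integer $n\ge1$,*
$$\mathrm{Good}\big(\ell,\,nK,\,n(\lambda+Ke_\ell),\,a,\,\tfrac12\big)\ \Longrightarrow\ \mathrm{Good}\big(\ell,K,\lambda,a,\tfrac1n\big).$$

*Proof.* Let $\mathcal S$ have at most $K$ members and cost at most $\lambda$. Let $q$ be the probability that $b$ is not $a$-good for $\mathcal S$. Decouple the indicator of goodness by Lemma 3, with $k=1$, and join $n$ copies.

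The $n$ indicators are conditionally independent given $\omega$, and each is independent of $\omega$. Hence they are independent. If $b$ is good for the union, it is good for every copy. So $(1-q)^n\ge\frac12$, which gives $q\le1/n$. ∎

**Lemma 5.** *Assume $T>0$ and $m^-(t)\le0\le m^+(t)$. Let $K\ge1$ and $M\ge160/m$ be integers, let $q\le\frac14$, and put $a'=a+80/(mM)$. Then*
$$\mathrm{Good}\big(\ell,\,4M^2\sqrt K,\,3M^2(\lambda+K^{3/2}e_\ell),\,a,\,q\big)\ \Longrightarrow\ \mathrm{Good}\big(\ell,K,\lambda,a',q+\tfrac1{10}\big).$$

*Proof.* By monotonicity of the hypothesis in $K$, it suffices to treat a family $\mathcal S$ with exactly $K$ members and cost at most $\lambda$. Decouple its vector of labels. Its cost is now at most $\bar\lambda=\lambda+K^{3/2}e_\ell$.

*Step 1: reference states.* By the hypothesis, $|u_b(\tau^+)|\ge m/2$ with probability at least $3/4$. Writing $\pi_+=\mathbb P(\chi_b(\tau^+)=+1)$, we get
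$$0\le m^+(t)=\mathbb E\,u_b(\tau^+)\le\pi_+-\tfrac m2\big(\tfrac34-\pi_+\big).$$
Thus $\pi_+\ge m/4$. Likewise $\tau^-$ has label $-1$ with probability at least $m/4$.

Decouple the labels of $\tau^+$ and of $\tau^-$, and join $M$ copies of each. The resulting family $\mathcal R$ has cost at most $2Me_\ell\le2M\bar\lambda$. Its labels on $b$ are independent. So both labels occur, except with probability at most $2(1-m/4)^M\le1/20$.

*Step 2: a smaller family.* Let $X$ be a uniformly chosen member of $\mathcal S$. It is a state of cost at most $\bar\lambda/K$, and
$$p=\mathbb P(\chi_b(X)=+1\mid\omega)$$
is non-random. Put $n=M^2K$ and $r=\lceil M^2\sqrt K\rceil\le n$.

Join $\mathcal S$, $\mathcal R$ and $n$ copies $X^1,\dots,X^n$ of $X$. Let $N(x)=\#\{i:X^i_x=+1\}$. The sitewise sorting of these copies is $Y^1,\dots,Y^n$, where $Y^j_x=+1$ if and only if $N(x)\ge j$. Let $\overline\tau$ and $\underline\tau$ be the sitewise maximum and minimum of $\mathcal R\cup\mathcal S$. Define
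$$\mathcal T=\mathcal R\ \cup\ \{\overline\tau,\underline\tau\}\ \cup\ \{X^1,\dots,X^r\}\ \cup\ \{Y^j:|j-np|\le r\}.$$
This family has at most $2M+3r+3\le4M^2\sqrt K$ members. By sorting, its cost is at most
$$2M\bar\lambda+(2M+1)\bar\lambda+M^2\bar\lambda+M^2\bar\lambda\le3M^2\bar\lambda .$$
Hence $b$ is $a$-good for $\mathcal T$ with probability at least $1-q$. Write $A=A_b(\mathcal T)$.

*Step 3: $\mathcal S$ is nearly constant on $A$.* We claim that, for $x,y\in b$,
$$\mathbb P\big(x,y\in A,\ \mathcal S_x\ne\mathcal S_y\big)\le2/M.\tag{7}$$

Let $\pi=\mathbb P(X_x\ne\chi_b(X)\mid\omega)$. If $\pi>r/(2n)$, the presence of $X^1,\dots,X^r$ in $\mathcal T$ gives
$$\mathbb P(x\in A\mid\omega)\le(1-\pi)^r\le\frac1{r\pi}\le\frac{2n}{r^2}.$$
Otherwise $\big|\mathbb E[N(x)\mid\omega]-np\big|\le n\pi\le r/2$. Chebyshev's inequality then gives $\mathbb P(|N(x)-np|>r\mid\omega)\le n/r^2$. Combining the two cases,
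$$\mathbb P\big(x\in A,\ |N(x)-np|>r\big)\le2/M^2.\tag{8}$$

Suppose $x,y\in A$ and both $N(x)$ and $N(y)$ are within $r$ of $np$. Then $N(x)=N(y)$, since otherwise some member $Y^j$ of $\mathcal T$ would differ at $x$ and $y$.

Now let $\varrho=\mathbb P(X_x\ne X_y\mid\omega)$. A union bound gives
$$\mathbb P(\mathcal S_x\ne\mathcal S_y\mid\omega)\le\min(1,K\varrho)\le\sqrt{K\varrho}.$$
Given $\omega$, the difference $N(x)-N(y)$ is a sum of $n$ i.i.d. terms in $\{0,\pm1\}$. The number $Z$ of nonzero terms is binomial$(n,\varrho)$. Given $Z$, the sum can vanish only if $Z$ is even, and then it does so with probability at most $\binom Z{Z/2}2^{-Z}\le(Z+1)^{-1/2}$. Since $\mathbb E[(Z+1)^{-1}\mid\omega]\le1/(n\varrho)$, we obtain, for $\varrho>0$,
$$\mathbb P(N(x)=N(y)\mid\omega)\le(n\varrho)^{-1/2}.$$
By conditional independence,
$$\mathbb P\big(N(x)=N(y),\ \mathcal S_x\ne\mathcal S_y\big)\le\sqrt{K/n}=1/M.$$
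Together with (8), this bounds the left side of (7) by $1/M+4/M^2\le2/M$.

*Step 4: conclusion.* By Steps 1–3 and Markov's inequality, the following all hold with probability at least $1-q-\frac1{10}$:

- $b$ is $a$-good for $\mathcal T$;
- both labels occur in $\mathcal R$;
- at most $40|b|^2/M$ ordered pairs $x,y\in A$ have $\mathcal S_x\ne\mathcal S_y$.

Work on this event. Since $|A|\ge m|b|/2$, some $x\in A$ has $\mathcal S_y\ne\mathcal S_x$ for at most $80|b|/(mM)$ sites $y\in A$. So every member of $\mathcal S$ is constant on a common set $A'\subset A$ with $|A'|\ge(m-a')|b|$.

Because both labels occur in $\mathcal R$, we have $\overline\tau=+1$ and $\underline\tau=-1$ on $A$. If a member $\sigma$ of $\mathcal S$ equals $+1$ on $A'$, then $\underline\tau\le\sigma\le\overline\tau$ gives
$$m+a\ \ge\ u_b(\overline\tau)\ \ge\ u_b(\sigma)\ \ge\ u_b(\underline\tau)+2(m-a')\ \ge\ m-3a'\ >0 .$$
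The case $\sigma=-1$ on $A'$ is symmetric. Thus $A'\subset A_b(\mathcal S)$, and $b$ is $a'$-good for $\mathcal S$. ∎

**Lemma 6.** *There is a constant $C_1$, depending only on $d,J,s,m$, such that the following hold for all integers $\ell\ge4/m$, $R\ge1$, $K\ge2$ and $L=R\ell$.*

*(i) $\mathrm{Good}(\ell,K,\lambda,a,q)$ implies $\mathrm{Good}(L,K,\lambda,a+C_1Rq,\frac1{10})$.*

*(ii) In case (II), $\mathrm{Good}(\ell,K,2\lambda+2e_\ell,a,q)$ implies*
$$\mathrm{Good}\Big(L,K,\lambda,\ a+C_1K\sqrt{q+L^s(\lambda+e_\ell)},\ \tfrac1{10}\Big).$$

*Proof.* Let $\mathcal S$ be $L$-periodic, with at most $K$ members and cost at most $\lambda$. Put $I=\{0,\dots,R-1\}^d$, $b(w)=b+\ell w$ and $B=\bigcup_{w\in I}b(w)$.

For $z\in\mathbb Z^d$, translating $\mathcal S$ by $-z-\ell w$, with $w$ uniform in $I$, gives an $\ell$-periodic family of the same cost. Hence
$$R^{-d}\sum_{w\in I}\mathbb P\big(b(w)+z\text{ is not $a$-good}\big)\le q.\tag{9}$$

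Say that $w$ and $w'$ *match* if $b(w)$ and $b(w')$ are $a$-good and each member has the same label on both. Let $\theta$ be the probability that independent uniform $w,w'\in I$ do not match.

By Markov's inequality, with probability at least $9/10$ some $w$ matches all but a fraction $10\theta$ of $I$. Suppose $a+10\theta\le m/6$. On this event each member satisfies
$$0<m-3a-20\theta\le\chi_{b(w)}(\sigma)\,u_B(\sigma)\le m+a+10\theta .$$
The cores of the matching blocks therefore lie in $A_B(\mathcal S)$, which has density at least $m-a-10\theta$. So $B$ is $(a+10\theta)$-good, and it remains to bound $\theta$.

(i) Let $v$ be a coordinate unit vector. Suppose $b(w)$ and $b(w+v)$ are good, but some member $\sigma$ has different labels on them. The sequence $u_{b(w)+jv}(\sigma)$, $0\le j\le\ell$, crosses $(-m/2,m/2)$ in steps of size at most $2/\ell$. So at least $m\ell/2-1\ge m\ell/4$ of the intermediate cubes are not good.

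By (9) and Markov's inequality, the probability that $w$ and $w+v$ do not match, averaged over $w\in I$, is at most $2q+4q/m\le6q/m$.

Connect $w$ to $w'$ by changing the coordinates one at a time. Each edge of $I$ is used by at most $R^{d+1}$ ordered pairs. Therefore $\theta\le q+6dRq/m$, which proves (i).

(ii) Fix a member $\sigma$. Translate it by $-\ell w$, with $w$ uniform in $I$, and decouple its labels on $\ell$-blocks. Join two copies $X,X'$ of the resulting state. This family has cost at most $2\lambda+2e_\ell$, and its two label fields are independent.

For $|v|_\infty<R$, let $f(v)=\mathbb P(\chi_b(X)\ne\chi_{b(v)}(X))$. The two labels have the same law, so each of the patterns $(+,-)$ and $(-,+)$ has probability $f(v)/2$.

With probability at least $f(v)^2/4-2q$, the state $X$ has the first pattern, $X'$ has the second, and both blocks are good for $(X,X')$. In that case every pair of sites, one from each of the two cores, contributes to (1). Hence
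$$2\lambda+2e_\ell\ \ge\ 2\ell^{-d}\,c\,(dL)^{-d-s}\Big(\frac{m\ell^d}2\Big)^2\sum_{|v|_\infty<R}\Big(\frac{f(v)^2}4-2q\Big).$$
By Cauchy–Schwarz,
$$R^{-d}\sum_{|v|_\infty<R}f(v)\le C\sqrt{q+L^s(\lambda+e_\ell)}.$$
The left side bounds the probability that $\sigma$ has different labels on $b(w)$ and $b(w')$. Summing over the members gives $\theta\le2q+CK\sqrt{q+L^s(\lambda+e_\ell)}$. ∎

**Proposition 7.** *Let $0<\delta\le m/12$. There are $K_0$ and $\ell_0$, depending only on $d,J,s,\gamma,m,\delta$, with the following property. Suppose that $T>0$, $|t|\le1$ and $m^-(t)\le0\le m^+(t)$. If*
$$\mathrm{Good}\big(L_0,K_0,L_0^{-\gamma},\delta,\tfrac1{10}\big)$$
*holds for some $L_0\ge\ell_0$, then $|m^\pm(t)\mp m|\le6\delta$.*

*Proof.* *Parameters.* Choose positive integers $\rho,\kappa,\nu$ with
$$\nu\le3\kappa-19,\qquad\gamma\rho\ge\nu+7,\qquad\nu=\begin{cases}\rho+2&\text{in case (I)},\\2\kappa+5&\text{in case (II)}.\end{cases}$$
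In case (I), take $\rho\ge9/(\gamma-1)$ and then $\kappa$ large. In case (II), take $\kappa=24$ and $\rho\ge60/\gamma$.

Let $C_2=160/m+2C_1$, and fix an integer $M_0\ge\max(2^\kappa,2C_2/\delta)$. Define
$$M_k=2^kM_0,\qquad K_k=M_k^\kappa,\qquad L_{k+1}=M_k^\rho L_k,\qquad a_0=\delta,\qquad a_{k+1}=a_k+C_2/M_k.$$
Then $a_k\le2\delta\le m/6$ for all $k$.

Write $M=M_k$, $\ell=L_k$ and $L=L_{k+1}$. We have $L_k\ge2^{k(k-1)/2}L_0$ and $s<\gamma<d/2$. So we can choose $\ell_0\ge4/m$ such that, for all $L_0\ge\ell_0$ and all $k$,
$$M^{6\kappa}e_\ell\le L^{-\gamma}\le M^{-\nu-7}\ell^{-\gamma},\qquad 2L^{s-\gamma}\le M^{-\nu}.\tag{10}$$

*Induction.* We prove $\mathrm{Good}(L_k,K_k,L_k^{-\gamma},a_k,\frac1{10})$ for all $k$. Assume it for $k$. Two applications of Lemma 5, using (10), give successively
$$\mathrm{Good}\Big(\ell,\,M^{2\kappa-6},\,M^{-3}\ell^{-\gamma},\,a_k+\tfrac{80}{mM},\,\tfrac2{10}\Big)$$
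and
$$\mathrm{Good}\Big(\ell,\,M^{4\kappa-18},\,M^{-6}\ell^{-\gamma},\,a_k+\tfrac{160}{mM},\,\tfrac3{10}\Big).$$

Since $K_{k+1}\le M^{\kappa+1}$, we have $M^\nu K_{k+1}\le M^{4\kappa-18}$. By (10),
$$M^\nu\big(4L^{-\gamma}+K_{k+1}e_\ell\big)\le5M^\nu L^{-\gamma}\le M^{-6}\ell^{-\gamma}.$$
So Lemma 4 with $n=M^\nu$ gives
$$\mathrm{Good}\Big(\ell,\,K_{k+1},\,4L^{-\gamma},\,a_k+\tfrac{160}{mM},\,M^{-\nu}\Big).$$

Now apply Lemma 6 with $R=M^\rho$ and $\lambda=L^{-\gamma}$. In case (I), part (i) increases the tolerance by $C_1M^{-2}$. In case (II), part (ii) increases it by at most $C_1M^{\kappa+1}\sqrt{2M^{-\nu}}$. Both are at most $2C_1/M$, which completes the induction.

*Conclusion.* Let $B_k=[0,L_k)^d\cap\mathbb Z^d$. Since $\tau^\pm$ have zero cost,
$$\mathbb P\big(m-6\delta\le|u_{B_k}(\tau^\pm)|\le m+2\delta\big)\ge\tfrac9{10}\quad\text{for all }k.\tag{11}$$

Moreover $u_{B_k}(\tau^+)\to m^+(t)$ in $L^1$. To see this, partition space into translates of a cube $\Lambda$. By FKG, $\mathbb E\mu^+_{h+t}$ is stochastically dominated by the product of copies of $\mathbb E\mu^+_{\Lambda,h+t}$. The mean magnetization of the latter tends to $m^+(t)$ as $\Lambda$ grows. The law of large numbers gives $\mathbb E(u_{B_k}(\tau^+)-m^+(t))_+\to0$. This suffices, because $\mathbb E\,u_{B_k}(\tau^+)=m^+(t)$.

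The same argument applies to $\tau^-$. Now (11) and $m^-(t)\le0\le m^+(t)$ give the result. ∎

## 5. The pure model

**Proposition 8.** *Let $h=0$, $t=0$, $0\le T<T_c$ and $m=m^*(T)$. As $\ell\to\infty$,*
$$\sup\Big\{\mathbb E\big||u_b(\sigma)|-m\big|:\ \sigma\text{ an $\ell$-periodic state with }F(\sigma)\le2\ell^{-\gamma}\Big\}\longrightarrow0 .$$

*Proof.* We begin with an elementary observation. Suppose that $D:\mathbb Z^d\to[0,\infty)$ and $\Gamma\ge1$ satisfy $D(0)=0$ and
$$D(z_1+\dots+z_j)\le\Gamma\sum_{i}D(z_i)\quad\text{for all }j\text{ and all }z_1,\dots,z_j.$$
Then, with $C$ independent of $D$, $\Gamma$ and $\ell$,
$$\ell^{-d}\sum_{|z|_\infty<\ell}D(z)\le C\,\Gamma\,\ell^s\sum_zJ_zD(z).\tag{12}$$
In case (II) this follows directly from the lower bound on $J$. In case (I), write each $z$ as a sum of $O(\ell)$ elements of a fixed finite subset of $\{J>0\}$.

*Zero temperature.* Here $F(\sigma)=\sum_zJ_zD(z)$, where $D(z)=\ell^{-d}\sum_{x\in b}\mathbb P(\sigma_x\ne\sigma_{x+z})$ is subadditive. By (12), $\mathbb E(1-u_b^2)\le C\ell^{s-\gamma}\to0$.

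*Positive temperature.* Put $\beta=1/T$, $\theta=\ell^{-(s+\gamma)/2}$ and $\psi(u)=2(|u|-m)_+$. We will prove that, as $\ell\to\infty$,
$$\Pi_\ell(\theta\psi)\le o(\theta),\tag{13}$$
$$\Pi_\ell(\theta u^2)-\Pi_\ell(-\theta u^2)\ge2\theta m^2-o(\theta).\tag{14}$$

These suffice. Since $(u^2-m^2)_+\le\psi(u)$ on $[-1,1]$, (13) gives $\Pi_\ell(\theta u^2)\le\theta m^2+o(\theta)$. Then (14) gives $\Pi_\ell(-\theta u^2)\le-\theta m^2+o(\theta)$. As $\ell^{-\gamma}=o(\theta)$, Lemma 2(b) yields, uniformly over the states considered,
$$\mathbb E\,\psi(u_b)\le o(1),\qquad\mathbb E\,u_b^2\ge m^2-o(1).$$
Hence $\mathbb E|u_b^2-m^2|\to0$, and $\big||u_b|-m\big|\le|u_b^2-m^2|/m$.

*Proof of (13).* Let $p(\cdot)=\lim T|\Lambda|^{-1}\log Z_\Lambda$ be the pure pressure as a function of the uniform field. Fix $\theta_1>0$. By convexity, $\Pi_\ell(\theta\psi)/\theta\le\Pi_\ell(\theta_1\psi)/\theta_1$ for large $\ell$.

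Deleting all couplings between different blocks changes $\Pi_\ell(\theta_1\psi)$ by $o(1)$, because $J$ is summable. In a single block, use $e^{a_+}\le1+e^a$ and spin-flip symmetry. This gives
$$\limsup_{\ell\to\infty}\Pi_\ell(\theta_1\psi)\le\big(p(2\theta_1)-p(0)-2\theta_1m\big)_+ .$$
Divide by $\theta_1$, let $\theta_1\downarrow0$, and use $p'(0+)=m$.

*Proof of (14).* Fix $\beta_1\in(1/T_c,\beta)$ and put $m_1=m^*(1/\beta_1)>0$. Let $\Lambda$ be made of blocks, and set all spins outside $\Lambda$ to $+1$. Let $H_\Lambda^+$ be the corresponding pure Hamiltonian, and let $Q$ be the average of $u_{b'}^2$ over the blocks $b'\subset\Lambda$.

For $\beta'\in[\beta_1,\beta]$, consider the two systems with weights
$$\exp\big(-\beta'H^+_\Lambda\pm\beta\theta|\Lambda|Q\big).$$
Write $Z_\pm$ for their partition functions and $\langle\cdot\rangle_\pm$ for their expectations. For $x,y\in\mathbb Z^d$, let $g_\pm(x,y)=\langle\sigma_x\sigma_y\rangle_\pm$ and $\Delta=g_+-g_-$. By the Griffiths inequalities, $g_+\ge m_1^2$.

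The couplings of the first system dominate the absolute values of those of the second. The Ginibre–Lebowitz inequality [G, L] therefore gives
$$\Delta(x,y)\ge\big|g_+(o,y)g_-(o,x)-g_+(o,x)g_-(o,y)\big|\quad\text{for all }o,x,y.\tag{15}$$
For completeness, take independent samples $\sigma,\sigma'$ of the two systems and put $\xi_x=\sigma_x\sigma'_x$. Given $\xi$, the law of $\sigma$ is ferromagnetic. By Griffiths' first inequality, $\sigma_x\sigma_y(1-\xi_x\xi_y)(1\pm\xi_o\xi_x)$ has nonnegative mean. Expanding gives (15).

Let $r_o(x)=g_-(o,x)/g_+(o,x)$, so that $r_o(o)=1$. By (15),
$$|r_o(x)-r_o(y)|\le m_1^{-4}\Delta(x,y),\qquad0\le\Delta(o,x)\le1-r_o(x).$$
Telescoping shows that $\Delta(x_0,x_j)\le m_1^{-4}\sum_{i=1}^j\Delta(x_{i-1},x_i)$ for any sequence of sites. So (12) applies with $\Gamma=m_1^{-4}$ to
$$D(z)=|\Lambda|^{-1}\sum_{x\in\mathbb Z^d}\Delta(x,x+z).$$

Let $\Phi(\beta')=|\Lambda|^{-1}\log(Z_+/Z_-)$. Then $0\le\Phi\le2\beta\theta$ and $\Phi'=\frac12\sum_zJ_zD(z)\ge0$. Choose $\beta'\in[\beta_1,\beta]$ with $\Phi'(\beta')\le2\beta\theta/(\beta-\beta_1)$. At this $\beta'$,
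$$\langle Q\rangle_+-\langle Q\rangle_-\le\ell^{-d}\sum_{|z|_\infty<\ell}D(z)\le C\ell^s\theta,$$
where $C$ does not depend on $\ell$ or $\Lambda$. By monotonicity of $\Phi$ and Jensen's inequality,
$$T\Phi(\beta)\ge T\Phi(\beta')\ge2\theta\langle Q\rangle_-\ge2\theta\big(m_1^2-C\ell^s\theta\big).$$

As $\Lambda$ grows, $T\Phi(\beta)$ tends to the left side of (14). Also $\ell^s\theta\to0$. Finally $m_1\to m$ as $\beta_1\uparrow\beta$, by Raoufi's theorem. This proves (14). ∎

## 6. Proof of Theorem 1

We may assume $\delta\le m^*(T_1)/12$, and it suffices to prove the theorem with $12\delta$ in place of $\delta$. Fix $T_0\in[0,T_1]$ and put $m=m^*(T_0)$. We first treat temperatures $T>0$ near $T_0$.

Let $\mathcal E_0$ and $F_0$ be the energy and cost of the pure model at $T_0$. We may evaluate them on the same states as $\mathcal E$ and $F$. Indeed, forgetting $h$, or adjoining an independent $h$, preserves causality. Put
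$$\epsilon=\mathbb E\big|[h_0+T\eta_0]-[T_0\eta_0]\big|\le(2W+4)\,\mathbb E\min(1,|h_0|)+|T-T_0| .$$
For every $\ell$-periodic state and every $|t|\le1$,
$$\big|\mathcal E(\sigma)-\mathcal E_0(\sigma)+t\,\mathbb E\,u_b(\sigma)\big|\le\epsilon.\tag{16}$$

**Choice of $t$.** Assume $\epsilon\le m\delta/2$. The pure model has zero-cost states of mean magnetization $\pm m$. For $T_0>0$ they come from Lemma 2, and for $T_0=0$ they are the constant configurations.

Compare them in (16) with the minimizers $\tau^\mp$ of $\mathcal E$. For $0<t'\le1$ we get
$$m^-(t')\ge m-2\epsilon/t',\qquad m^+(-t')\le-m+2\epsilon/t' .$$
The functions $m^-\le m^+$ are nondecreasing. Hence
$$t:=\inf\{t':m^+(t')\ge0\}$$
satisfies $|t|\le2\epsilon/m\le\delta$.

Being monotone limits of continuous nondecreasing finite-volume functions, $m^+$ is right-continuous and $m^-$ is left-continuous. Therefore
$$m^-(t)\le0\le m^+(t).\tag{17}$$
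If $h_0$ is symmetric, we take $t=0$ instead. Then (17) follows from $-m^+(0)=m^-(0)\le m^+(0)$.

In either case, (16) gives
$$F_0(\sigma)\le F(\sigma)+6\epsilon/m\quad\text{for every state }\sigma.\tag{18}$$

**The initial scale.** Take $K_0$ and $\ell_0$ from Proposition 7, and put $\delta'=\delta/(K_0+1)$. By Proposition 8, there is $L_0\ge\ell_0$ such that every $L_0$-periodic state with $F_0\le2L_0^{-\gamma}$ satisfies
$$\mathbb P\Big(\big||u_b|-m\big|>\delta'\Big)\le\frac1{10(K_0+2)}.$$
This $L_0$ does not depend on $T$ or on the law of $h$. Assume now also that $6\epsilon/m\le L_0^{-\gamma}$.

Let $\mathcal S$ be an $L_0$-periodic family with at most $K_0$ members and $F(\mathcal S)\le L_0^{-\gamma}$. Let $\overline\sigma$ and $\underline\sigma$ be its sitewise maximum and minimum. By sorting and (18), these two states and all members of $\mathcal S$ have $F_0\le2L_0^{-\gamma}$. So with probability at least $9/10$ they all satisfy $\big||u_b|-m\big|\le\delta'$.

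On this event, a member with label $+1$ differs from $\overline\sigma$ on at most $\delta'|b|$ sites of $b$. A member with label $-1$ differs from $\underline\sigma$ on at most $\delta'|b|$ sites.

If both labels occur, the set $\{\overline\sigma=+1,\ \underline\sigma=-1\}$ has density
$$\tfrac12\big(u_b(\overline\sigma)-u_b(\underline\sigma)\big)\ge m-\delta'$$
in $b$. If only the label $+1$ occurs, use instead the set $\{\overline\sigma=+1\}$, whose density is $\frac12(1+u_b(\overline\sigma))\ge m-\delta'$. The remaining case is symmetric.

Removing the sites of disagreement leaves a subset of the core of density at least $m-(K_0+1)\delta'=m-\delta$. Hence $\mathrm{Good}(L_0,K_0,L_0^{-\gamma},\delta,\frac1{10})$ holds.

**Conclusion.** By (17) and Proposition 7,
$$|m^\pm(t)\mp m^*(T_0)|\le6\delta$$
whenever $|T-T_0|$ and $\mathbb E\min(1,|h_0|)$ are below a positive threshold depending on $T_0$ and $\delta$.

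Applied with $h=0$, this also gives $|m^*(T)-m^*(T_0)|\le6\delta$. Hence $|m^\pm(t)\mp m^*(T)|\le12\delta$. Finitely many of these neighbourhoods cover $[0,T_1]$, so a single $\varepsilon$ works for all $T\in(0,T_1]$.

Finally, $m^+(t)-m^-(t)\ge2m-12\delta>0$. So the event $\{\mu^+_{h+t}\ne\mu^-_{h+t}\}$ has positive probability. It is translation invariant and $h$ is i.i.d., so it has probability one. ∎

## References

[ABM] L. Affonso, R. Bissacot, J. Maia, *Phase transitions in multidimensional long-range random field Ising models*, arXiv:2307.14150.

[AW] M. Aizenman, J. Wehr, *Rounding effects of quenched randomness on first-order phase transitions*, Comm. Math. Phys. 130 (1990).

[BK] J. Bricmont, A. Kupiainen, *Phase transition in the 3d random field Ising model*, Comm. Math. Phys. 116 (1988).

[COP] M. Cassandro, E. Orlandi, P. Picco, *Phase transition in the 1d random field Ising model with long range interaction*, arXiv:0804.3672.

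[CZLZ] Y. Chen, J. Zhou, R. Liu, H.-J. Zhou, *The stability of long-range order in disordered systems: a generalized Ding–Zhuang argument*, arXiv:2507.11445.

[DHM] J. Ding, F. Huang, J. Maia, *Phase transitions in low-dimensional long-range random field Ising models*, arXiv:2412.19281.

[DLX] J. Ding, Y. Liu, A. Xia, *Long range order for three-dimensional random field Ising model throughout the entire low temperature regime*, arXiv:2209.13998.

[DSS] J. Ding, J. Song, R. Sun, *A new correlation inequality for Ising models with external fields*, arXiv:2107.09243.

[DZ] J. Ding, Z. Zhuang, *Long range order for random field Ising and Potts models*, arXiv:2110.04531.

[FV] S. Friedli, Y. Velenik, *Statistical Mechanics of Lattice Systems*, Cambridge University Press, 2017.

[G] J. Ginibre, *General formulation of Griffiths' inequalities*, Comm. Math. Phys. 16 (1970).

[GRST] N. Gozlan, C. Roberto, P.-M. Samson, P. Tetali, *Transport proofs of some discrete variants of the Prékopa–Leindler inequality*, arXiv:1905.04038.

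[I] J. Z. Imbrie, *The ground state of the three-dimensional random-field Ising model*, Comm. Math. Phys. 98 (1985).

[IM] Y. Imry, S.-k. Ma, *Random-field instability of the ordered state of continuous symmetry*, Phys. Rev. Lett. 35 (1975).

[L] J. L. Lebowitz, *Coexistence of phases in Ising ferromagnets*, J. Stat. Phys. 16 (1977).

[LP] J. L. Lebowitz, C.-E. Pfister, *Surface tension and phase coexistence*, Phys. Rev. Lett. 46 (1981).

[Ma] J. Maia, *Phase transitions in Ising models: the semi-infinite with decaying field and the random field long-range*, PhD thesis, University of São Paulo, arXiv:2403.04921.

[Mar] K. Marton, *A simple proof of the blowing-up lemma*, IEEE Trans. Inform. Theory 32 (1986).

[R] A. Raoufi, *Translation-invariant Gibbs states of the Ising model: general setting*, Ann. Probab. 48 (2020); arXiv:1710.07608.
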